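\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sph}{\mathbb S}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\Ell}{\mathrm{Ell}^{geo}}
\newcommand{\ind}{\mathbf{Index}_t}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\six}{\langle 6\rangle}
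\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.} {\em #2}\par\smallskip}

\begin{document}

\title[Geometric cycles and twisted elliptic homology]{Geometric cycles, determinantal modification and twisted elliptic homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe twisted elliptic homology by geometric cycles and relations, in the manner of Baum and Douglas. Let $X$ be a space with a twisting $\alpha:X\to K(\ZZ,4)$. The main result is that $\TMF_*(X,\alpha)$ is obtained from the bordism group of $\alpha$-twisted string manifolds over $X$ by inverting the manifolds whose Witten genus is a power of the discriminant, and imposing one explicit relation: small resolutions of determinantal hypersurfaces, and their products over the sheets of a finite covering, are zero. No prime is inverted. We also show that the Conner--Floyd isomorphism for $\TMF$ fails at the primes $2$ and $3$, so that relations among closed string manifolds alone do not suffice.
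\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Baum and Douglas \cite{BD} showed that K-homology can be built from manifolds. A cycle is a closed $Spin^c$ manifold with a vector bundle, and the only relation beyond bordism and direct sum is vector bundle modification. Wang \cite{W} carried this over to twisted K-homology; see also \cite{BCW}. In the last section of \cite{W} he defined twisted string manifolds over a space $X$ with a twisting $\alpha:X\to K(\ZZ,4)$, and suggested that they should serve twisted elliptic cohomology. The twisted groups $\TMF_*(X,\alpha)$ of topological modular forms have since been constructed by Ando, Blumberg and Gepner \cite{ABG}, together with a topological index
\[
\ind:\Omega^{String}_*(X,\alpha)\longrightarrow \TMF_*(X,\alpha)
\]
which refines the Witten genus. The construction of the target uses obstruction theory and involves no manifolds. The Baum--Douglas problem asks whether twisted string manifolds generate this target, and what the relations between them are. In this paper we answer both questions.

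The basic relation is the following. Let $V,V'$ be complex vector bundles of the same rank over a closed manifold $N$, with an isomorphism $\det V\cong\det V'$. For a generic homomorphism $\varphi:V\to V'$,
\[
Z(\varphi)=\{(x,l)\in\mathbb P(V): l\subset\ker\varphi_x\}
\]
is a closed manifold. It is the small resolution of the hypersurface $\det\varphi=0$. Since $\det\varphi$ is a function on $N$, the smoothing $\det\varphi=\epsilon$ of this hypersurface bounds. The relation says that the small resolution is zero as well. We allow $V$ and $V'$ to be Real bundles in the sense of Atiyah, and we allow them to live on a finite covering of $N$, in which case we take the product over the sheets. We call the resulting twisted string manifolds \emph{determinantal cycles} (Definition \ref{def:det}).

Let $\cS\subset\Omega_*^{String}$ be the multiplicative set of classes whose Witten genus is a power of the discriminant $\Delta$. We define \emph{geometric twisted elliptic homology} by
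\[
\Ell_*(X,\alpha)=\cS^{-1}\Omega_*^{String}(X,\alpha)\big/(\text{determinantal cycles}).
\]

\medskip
\noindent{\bf Main Theorem} (Cf. Theorems \ref{thm:vanish} and \ref{thm:main}). {\em Let $X$ be a CW complex with a twisting $\alpha:X\to K(\ZZ,4)$. The topological index of every determinantal cycle is zero, and in the resulting commutative diagram
\[
\xymatrix{
&\Omega^{String}_*(X,\alpha)\ar[dl]\ar[dr]^{\ind}&\\
\Ell_*(X,\alpha)\ar[rr]^{\mu}&&\TMF_*(X,\alpha)}
\]
the assembly map $\mu$ is an isomorphism.}
\medskip

The theorem includes all $2$- and $3$-torsion. For a point it gives a presentation of the ring $\pi_*\TMF$ in terms of manifolds.

For K-theory, the theorems of Conner--Floyd \cite{CF} and Hopkins--Hovey \cite{HH} say that bordism determines the theory by a change of coefficients. We show in Theorem \ref{thm:CF} that the corresponding map
\[
\Omega^{String}_*(X)\otimes_{\Omega_*^{String}}\pi_*\TMF\longrightarrow\TMF_*(X)
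\]
fails to be injective, both at $2$ and at $3$. Thus a relation involving families cannot be avoided.

Geometric models for other forms of elliptic homology were given by Landweber--Ravenel--Stong \cite{LRS} with $2$ inverted, and integrally by Kreck--Stolz \cite{KS} using $\mathbb{HP}^2$-bundles. Those theories belong to the Ochanine genus. Jakob's description \cite{Ja} applies to $\TMF$, but its cycles carry a $\TMF$-cohomology class as part of their data. For $\TMF$ itself, the closest results that we know concern a point. Devalapurkar \cite{De}, following Hopkins and Mahowald, proved that $\Omega^{String}_*\to\pi_*\mathrm{tmf}$ is onto. McTague \cite{Mc} showed that, with $6$ inverted, the kernel of the Witten genus is generated by Cayley plane bundles. Laures--Schuster \cite{LS} and Tokic \cite{Tok} split $K(2)$-local string bordism after an extension of scalars. The use of small resolutions to characterize an elliptic genus goes back to Totaro \cite{Tot}.

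In Section \ref{sec:review} we collect the results that we quote, and in Section \ref{sec:cycles} we define determinantal cycles. In Section \ref{sec:cubic} we show that the determinantal relation is a residue theorem, and that it cuts out the elliptic curves among all formal groups with a cubical structure. In Section \ref{sec:level} we construct level structures on string bordism itself. The vanishing of the index is proved in Section \ref{sec:vanish}, and the isomorphism in Section \ref{sec:main}. The difficulty lies at the supersingular curves in characteristics $2$ and $3$. There the wild automorphisms permute the equations freely, and the invariant equations are multiplicative norms. This is the reason for the finite coverings in the relation. Section \ref{sec:final} treats the Conner--Floyd map.

\section{Review of twisted string bordism and $\TMF$}\label{sec:review}

We write $\otimes$ for the smash product, $E[Y]=E\otimes Y_+$, and $E_0=\pi_0E$. An \emph{even} ring spectrum is also understood to be weakly periodic. An $E$-module $N$ is \emph{flat} if $N_0$ is flat over $E_0$ and $\pi_*N=\pi_*E\otimes_{E_0}N_0$. Put
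\[
R=MString,\qquad T=\TMF,\qquad A=\Sph[K(\ZZ,3)].
\]
The fibre of $BString\to BSpin$ gives an $E_\infty$ map $A\to R$, and the string orientation \cite{AHR} is an $E_\infty$ map $R\to T$.

\begin{definition}[Cf. \cite{W}]
Let $\zeta$ be a stable real vector bundle over $N$, and let $\iota:N\to X$ be a map. An \emph{$\alpha$-twisted string structure} on $\zeta$ is a spin structure together with a homotopy between $\frac{p_1}{2}(-\zeta)$ and $\alpha\circ\iota$. An $\alpha$-twisted string manifold is a manifold over $X$ with such a structure on its tangent bundle.
\end{definition}

The twisting determines a principal $K(\ZZ,3)$-bundle over $X$, whose suspension spectrum is an $A$-module $Q_\alpha$. By the Pontrjagin--Thom construction and \cite{ABG},
\begin{equation}\label{eq:twist}
\Omega^{String}_*(X,\alpha)=\pi_*(Q_\alpha\otimes_AR),\qquad \TMF_*(X,\alpha)=\pi_*(Q_\alpha\otimes_AT),
\end{equation}
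and $\ind$ is induced by $R\to T$. The shearing map identifies the pushout of spectra $bstring\oplus_{\Sigma^3H\ZZ}bstring$ with $bstring\oplus bspin$. Hence
\begin{equation}\label{eq:shear}
R\otimes_AR\simeq R[BSpin]
\end{equation}
as algebras over the second factor, and the multiplication corresponds to the augmentation.

We use the following known results.

\begin{enumerate}
\item[(I)] For $E$ even, $E_0MU\six$ is a free module and classifies cubical structures on the formal group of $E$ \cite{AHS}. Rationally, a cubical structure is the third difference of a series $\vartheta(w)=w+\cdots$. The string orientation gives every elliptic curve its canonical cubical structure, for which $\vartheta$ is the Weierstrass sigma function \cite{AHS,AHR}.

\item[(II)] For each prime $p$ there is a non-zero finite complex $F$ with even cells such that $MU\six_{(p)}\otimes F$ is a wedge of suspensions of $BP$; for $p\geq5$ one can take $F=\Sph$ \cite{HR}. Since $R$ is an $MU\six$-algebra, the thick subcategory theorem shows that $R_{(p)}\to R_{(p)}\otimes MU$ is descendable \cite[\S3]{Ma}. So modules satisfy descent along this map, and the Adams--Novikov spectral sequence of $R_{(p)}$ has a horizontal vanishing line at a finite page.

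\item[(III)] The space $K(\ZZ,3)$ is $K(1)$-acyclic, and $K(2)_*K(\ZZ,3)$ is an ind-\'etale algebra \cite{RW}. At $p=2$, the groups $K(n)_*BSpin$ and $K(n)_*BString$ lie in even degrees for $n=1,2$ \cite{KL,KLW}. The ring $K(2)^*BSpin$ is a power series ring on classes which restrict on maximal tori to the elementary symmetric functions of the $z_i\bar z_i$. Here $z_i,\bar z_i$ are the first Chern classes of conjugate line bundles. This is \cite[Theorem 1.2 and \S3]{La} for $p=2$, and is classical for odd $p$.

\item[(IV)] The stack defined by $MU_*T$ is the moduli stack $\cM_{ell}$ of elliptic curves. The ring $T_0$ is Noetherian, and $T^0(F)$ is finitely generated for $F$ finite. For $\ell\ge3$, the affine scheme $\cM(\ell)$ of level $\ell$ structures gives a faithful $GL_2(\ZZ/\ell)$-Galois extension $\TMF(\ell)$ of $T[1/\ell]$ \cite{MM}. With the action of $-1$, the spectrum $\TMF_1(3)$ is Real orientable, and $\pi_{k\rho}^{C_2}\to\pi_{2k}$ is bijective, where $\rho$ is the regular representation \cite{HM}.
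\end{enumerate}

Ind-\'etale extensions of $\pi_0$ lift uniquely to $E_\infty$ rings \cite[\S7.5]{Lu}. We use this for localizations and strict henselizations.

Let $E\to B$ be a faithful $G$-Galois extension with $G$ finite \cite{Ro}. It is descendable. For $H\subset G$ we have $B_{hH}\simeq B^{hH}$, and these spectra commute with tensoring by $E$-modules. There are transfers $\Tr_H^G$, and the $E_\infty$ structure gives multiplicative norms $N^H:B_0\to\pi_0B^{hH}$ lifting $x\mapsto\prod_{h\in H}hx$. Expanding a product of sums gives
\begin{equation}\label{eq:norm}
N^H(x+y)=\sum_{U}\Tr_{H_U}^H\bigl(N_U(x)\,N_{H\setminus U}(y)\bigr).
\end{equation}
Here $U$ runs over the orbits of subsets of $H$, its stabilizer is $H_U$, and $N_U(x)$ is the product of the classes $N^{H_U}(hx)$ over the cosets $H_Uh\subset U$.

\begin{lemma}\label{lem:galois}
Let $E\to B$ be a faithful $G$-Galois extension.
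\begin{enumerate}
\item For $\beta\in B_0$ and any $E$-module $L$, the element $\Tr(\beta)\in E_0$ annihilates the kernel of $\pi_*L\to\pi_*(L\otimes_EB)$. If $F$ is a finite spectrum, an element of $E_0$ which is nilpotent on $F\otimes B$ is nilpotent on $F\otimes E$.
\item The ring $B_0$ is integral over $E_0$, and $G$ is transitive on the primes over a given prime.
\item Let $\delta:W\to E$ be a map of spectra, and let $v\in B_0$ lie in the image of $\pi_0(B\otimes W)$. Then the map $y\mapsto\Tr_H^G(N^H(v)y)$ from $B^{hH}$ to $E$ factors through the $E$-linear map $E\otimes D_{|H|}W\to E$ defined by $\delta$, where $D_kW=(W^{\otimes k})_{h\Sigma_k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim (1) follows from the projection formula and descendability.

The elementary symmetric functions of the conjugates of an element of $B_0$ are sums of transfers of norms, so they come from $E_0$. This gives integrality. If two primes lie in different orbits, choose an element of the first which lies in no conjugate of the second. Its norm separates their images. This proves (2).

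For (3), let $w\in\pi_0(B\otimes W)$ lift $v$. Composing $w^{\otimes H}$ with the twisted multiplication $B^{\otimes H}\to B$ gives an $H$-equivariant $B$-linear map $B\to B\otimes W^{\otimes H}$. Its composite with $W^{\otimes H}\to E$ is multiplication by $N^H(v)$. The transfer $B\to E$ is $E$-linear and $H$-invariant, so we may apply it before $W^{\otimes H}\to E$. Now pass to homotopy orbits.
\end{proof}

\section{Determinantal cycles and geometric twisted elliptic homology}\label{sec:cycles}

A \emph{Real bundle} on a double covering $\tilde N\to N$ is a complex vector bundle on $\tilde N$ with an antilinear involution covering the deck transformation. It has an underlying real bundle on $N$, which we denote by the same letter. The trivial Real line bundle is denoted $\rho$.

Give $KU$ the conjugation action. Realification is an equivariant map to $KO$ with the trivial action. The spectrum $(\tau_{\ge6}KU)_{hC_2}$ is $5$-connected, so $\tau_{\geq 6}KU\to KO$ lifts uniquely and equivariantly to $\tau_{\ge8}KO$; compare \cite{LO}. In the same way $\tau_{\ge4}KU$ maps to $\tau_{\ge4}KO$. It follows that a Real virtual bundle $\xi$ of rank zero with trivialized determinant has a canonical spin structure. It also follows that $\xi\otimes(L^*-\rho)$ has a canonical string structure for every Real line bundle $L$.

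\begin{definition}\label{def:det}
A \emph{determinantal datum} of degree $k\ge1$ over $(X,\alpha)$ consists of
\begin{enumerate}
\item a closed manifold $N$, a map $\iota:N\to X$, and a $k$-fold covering $\pi:N'\to N$;
\item Real bundles $V,V'$ of equal rank on a double covering of $N'$, and a Real isomorphism $\det V\cong\det V'$;
\item an $\alpha$-twisted string structure on $TN+\pi_*(V-V'-\rho)$, where $\pi_*$ is the direct sum over the sheets.
\end{enumerate}
For a generic Real homomorphism $\varphi:V\to V'$, the associated \emph{determinantal cycle} is
\[
Z=\bigl\{(x,(l_y)_{y\in\pi^{-1}(x)}):\ l_y\in\mathbb P(V_y),\ \varphi_y(l_y)=0\bigr\}.
\]
\end{definition}

Let $L$ be the tautological line bundle. Then $Z$ is the transverse zero set of a section of $\pi_*\Hom(L,V')$, on a bundle of products of projective spaces with vertical tangent bundle $\pi_*(\Hom(L,V)-\rho)$. So $Z$ is a closed manifold of dimension $\dim N-2k$, and
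\[
TZ=\bigl(TN+\pi_*(V-V'-\rho)\bigr)+\pi_*\bigl((V-V')\otimes(L^*-\rho)\bigr).
\]
The last term is a string bundle. Hence $Z$ is an $\alpha$-twisted string manifold over $X$.

\begin{definition}
A \emph{geometric cycle} for $(X,\alpha)$ is a formal quotient $M/P$, of degree $\dim M-\dim P$. Here $M$ is a closed $\alpha$-twisted string manifold over $X$, and $P$ is a closed string manifold whose Witten genus is a power of $\Delta$. The group $\Ell_*(X,\alpha)$ is the set of geometric cycles modulo the following relations, with addition given by disjoint union over a common denominator.
\begin{enumerate}
\item {\bf Bordism} of $M$ and of $P$.
\item {\bf Periodicity:} $M/P\sim(M\times P')/(P\times P')$.
\item {\bf Determinantal modification:} $M/P\sim(M\sqcup Z)/P$ for any determinantal cycle $Z$ with $\dim Z=\dim M$.
\end{enumerate}
\end{definition}

We now express (3) in terms of spectra. Let $\tilde W_n$ be the Thom spectrum of $V-V'-\rho$ over the classifying space of $\{(g,g')\in U(n)^2:\det g=\det g'\}$. It carries the conjugation action, and we put $W_n=(\tilde W_n)_{hC_2}$. Compose the Pontrjagin--Thom collapse of $\mathbb P(V)$, the zero section of $\Hom(L,V')$, and the Thom class of the string bundle $-(V-V')\otimes(L^*-\rho)$. This gives a map $W_n\to R$.

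Adding a trivial summand to $V$ and $V'$ does not change this map, since $\mathbb P(V)\subset\mathbb P(V\oplus\rho)$ is the zero set of a section of $L^*$. In the limit we obtain
\begin{equation}\label{eq:W}
\delta:W=\tilde W_{hC_2}\longrightarrow R,\qquad \tilde W\simeq\Sigma^{-\rho}MSU\otimes BU_+ .
\end{equation}

The extended power $D_kW_n$ is the Thom spectrum of $\pi_*(V-V'-\rho)$ over the classifying space of the data (1) and (2) of Definition \ref{def:det}, with $X$ omitted. The $E_\infty$ structure of $R$ is given by direct sum over sheets. So the Pontrjagin--Thom construction identifies the classes of determinantal cycles of degree $k$ with the image of
\begin{equation}\label{eq:rel}
\pi_*(Q_\alpha\otimes_AR\otimes D_kW)\longrightarrow\pi_*(Q_\alpha\otimes_AR).
\end{equation}

\section{Cubical structures and residues}\label{sec:cubic}

Consider a formal group with a cubical structure over a ring $O$. Locally, choose a coordinate $z$ and an invariant differential $\omega$. We use $w$ both for a point of the formal group and for its coordinate.

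Let $\xi=V-V'$ be as above, without Real structure. Its Chern roots $a_i,b_i$ satisfy $\sum a_i=\sum b_i$ in the formal group. The bundle $\xi\otimes(L^*-1)$ has a Thom class coming from $z$ and another coming from the cubical structure. Their ratio is a unit $U_\xi(w)$ with $U_\xi(0)=1$. Following \cite{AFG}, put
\[
f_\xi(w)=U_\xi(w)\prod_i\frac{z(b_i-w)}{z(a_i-w)}\in O((w))[[a,b]].
\]
The ratio is taken in the order which makes $f_\xi$ rationally a constant multiple of $\prod\vartheta(b_i-w)/\vartheta(a_i-w)$. The universal cases are torsion free, so (I) gives the following.
\begin{enumerate}
\item[(a)] We have $f_{\xi+\xi'}=f_\xi f_{\xi'}$. A change of coordinate multiplies $f_\xi$ by a unit independent of $w$.
\item[(b)] The series $U_\xi$ for $\xi=(L_1-1)(L_2-1)$ determines the cubical structure.
\item[(c)] For an elliptic curve, $f_\xi$ is a rational function with divisor $\sum[b_i]-\sum[a_i]$.
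\end{enumerate}

By Quillen's formula for projective bundles \cite{Q}, the restriction of $\delta$ to a maximal torus is a unit times $\Res_{w=0}f_\xi\,\omega$. Let $I_\delta\subset O$ be the ideal generated by the coefficients of these residues, for all ranks. The maximal torus surjects in homology. So for an even $R$-algebra $E$, the ideal $I_\delta\subset E_0$ is the image of $\delta:E_0\tilde W\to E_0$.

Now take $V$ trivial and $V'$ the universal $SU(n)$-bundle. Then $f_\xi$ is a unit times $w^{-n}\prod(w-z(b_i))$, and the unit is $1$ when all $b_i$ vanish. The Chern classes $c_2,\dots,c_n$ are free variables, and $c_1$ is a power series in them. Up to sign, the coefficient of $c_i$ in $f_\xi$ is therefore a Laurent series
\[
x_i=w^{-i}+(\text{terms with at most a simple pole}),\qquad i\ge2 .
\]
By (a), the span of $1,x_2,\dots,x_n$ does not depend on the coordinate. Put $x=x_2$ and $y=x_3$.

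Let $MUP$ be periodic complex bordism. Let $\cX$ and $\cX_U$ be the stacks presented by $MUP_0R$ and $MUP_0MU\six$. They are affine over the stack $\cM_{FG}$ of formal groups, and we have maps $\cM_{ell}\xrightarrow{i}\cX\to\cX_U$. Let $\cM_{cub}\supset\cM_{ell}$ be the stack of Weierstrass cubics.

\begin{proposition}\label{prop:gamma}
There is an affine morphism $\gamma:\cX\to\cM_{cub}$ such that $\gamma\circ i$ is the inclusion. For $p=2,3$, the Hasse invariant of $\gamma$ is a unit multiple of $v_1$ modulo $p$. Some power of $\gamma^*\Delta$ is the Hurewicz image of an element of $\cS$.
\end{proposition}

\begin{proof}
There are unique $a_1,\dots,a_4$ such that $g=y^2+a_1xy+a_3y-x^3-a_2x^2-a_4x$ has at most a simple pole. The residue of $g$ lies in $MU_{10}R$. This group is torsion free, because below degree $12$ the homology of $BString$ is $\ZZ$ in degrees $0$ and $8$ and zero otherwise.

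Rationally $\vartheta$ is odd in a logarithmic coordinate. So we may take $x$ even and $y$ odd, and then $g$ is even. Hence the residue vanishes, and we can put $a_6=g(0)$. Replacing $x,y$ by another basis of the same flag changes the $a_i$ by a Weierstrass transformation. This defines $\gamma$, and $\gamma\circ i$ is the inclusion by (c).

A choice of Weierstrass equation for $\gamma$ is a choice of $x$ and $y$, and this determines the coordinate $-x/y$. So the pull-back of $\cX$ to the scheme of Weierstrass equations is closed in an affine scheme. Thus $\gamma$ is affine.

For $p=2,3$, the Hasse invariant is a primitive element of $MU_{2p-2}(R)/p=MU_{2p-2}/p$. It is therefore a multiple of $v_1$, and the multiple is non-zero by restriction along $i$.

Finally, $\gamma^*\Delta$ lies on the zero line of the Adams--Novikov spectral sequence of $R$. The higher lines are torsion, so by the Leibniz rule a power of any class on the zero line survives one more page. By (II), only finitely many pages have non-zero differentials.
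\end{proof}

The proof of the next result is a variant of Krichever's construction of a curve from a ring of Laurent series \cite{Mu}.

\begin{proposition}\label{prop:residue}
Consider an $O$-point of $\cX$ at which $\gamma^*\Delta$ is a unit, and let $\cE$ be its image under $\gamma$. Then $I_\delta=0$ if and only if the coordinates $x,y$ identify the given formal group and cubical structure with those of $\cE$.
\end{proposition}

\begin{proof}
For an elliptic curve, $I_\delta=0$ by (c) and the residue theorem.

Conversely, suppose $I_\delta=0$. Let $\mathcal O\subset O((w))$ be the span of the coefficients of all the $f_\xi$. It is a subring by (a), and $\Res(g\omega)=0$ for all $g\in\mathcal O$. We claim that $1,x_2,x_3,\dots$ is a basis of $\mathcal O$.

Subtracting a combination of these elements, we may assume that a given $g\in\mathcal O$ has the form $g_{-1}w^{-1}+\sum_{m\ge1}g_mw^m$. The equation $\Res(g\omega)=0$ gives $g_{-1}=0$. The equations $\Res(gx_{m+1}\omega)=0$ then give $g_m=0$, by induction on $m$. This proves the claim.

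Hence $x$ and $y$ satisfy the Weierstrass equation of $\cE$, and $\mathcal O$ is the coordinate ring of $\cE-0$. The given formal scheme is thereby identified with $\widehat\cE$.

Let $a,b$ be points of the formal group over an $O$-algebra. The function $f_\xi$ with divisor $[a+b]+[0]-[a]-[b]$ is a unit on $\cE-0$, with inverse $f_{-\xi}$. So this divisor is principal on $\cE$, and the two group laws agree by Abel's theorem. Moreover $f_\xi$ agrees up to a constant with the function given by the canonical cubical structure. Since $U_\xi(0)=1$, the cubical structures agree by (b).
\end{proof}

\section{Level structures on string bordism}\label{sec:level}

Fix a prime $p$, and localize at $p$. Put $\ell=3$ if $p\neq3$, and $\ell=4$ if $p=3$. We first need the homology of $BSpin$ and $BString$ before completion; see the remark on this point in \cite[\S3]{La}.

\begin{lemma}\label{lem:bspin}
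Let $E=\TMF(\ell)$. The modules $E[BSpin]$ and $E[BString]$ are flat, and their homotopy groups are quotients of $E_*BSU$ and $E_*BU\six$ respectively.
\end{lemma}

\begin{proof}
For odd $p$, the maps $BSU\to BSpin$ and $BU\six\to BString$ have sections. Let $p=2$, and let $Y\to Y'$ be either map. Its fibre is $Spin/SU$. This space has torsion-free even homology, since $SO/U\simeq Spin/SU\times\CP^\infty$.

\step{1}{For $n=1,2$, the Hopf kernel of $K(n)_*(Spin/SU)\to K(n)_*BU$ is reduced.}

Extend scalars to an algebraically closed field $k$, so that the formal group is multiplicative or is that of $y^2+y=x^3$. Write $K_0$ for the resulting homology, $\bar z=[-1](z)$ and $u=z\bar z$. If the kernel is not reduced, the Hopf kernel of its Frobenius contains a primitive element $e\ne0$ with $e^2=0$.

Let $\beta(z)\in K_0BU[[z]]$ be the standard grouplike series, and write $d\log\beta=\sum s_iz^{i-1}dz$. The $s_i$ are linearly independent primitives, and $s_{2i}=s_i^2$. The map $BU\to SO/U$ induced by $\Sigma^2ku\to\Sigma^2ko$ imposes the relation $\beta(z)\beta(\bar z)=1$. Its composite with $SO/U\to BU$ sends $\beta(z)$ to $\beta(z)/\beta(\bar z)$.

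The ring $H^*(SO/U;\FF_2)$ is polynomial on classes of degrees $4i+2$, which are detected on $\CP^\infty$. So $s_1,s_3,\dots$ form a basis for the primitives of $K_0(SO/U)$. Write $e=\sum_{i\le m}\lambda_is_{2i+1}$ with $\lambda_m\ne0$, and regard $e$ as a functional on $k[[z]]dz$.

Since $e$ vanishes in $K_0BU$, it annihilates the image of $1+[-1]^*$. This image is $(z+\bar z)k[[u]]\omega=u^nk[[u]]\omega$. But $e(u^m\omega)\neq0$, so $m<n$. The class $s_1$ has non-zero image in $K_0\CP^\infty$, so it does not come from $Spin/SU$. Therefore $n=2$ and $m=1$.

In this case $\omega=dz$ and $u=z^2+z^5+\cdots$. Over $K_0(SO/U)$ the form $d\log\beta$ is invariant, so it is a power series in $u$ times $dz$. Comparing coefficients gives $s_2=0$ and $s_6=s_3$. Hence $e^2=\lambda_1^2s_3\neq0$, a contradiction.

\step{2}{The bar spectral sequence.}

Let $H$ be the Hopf kernel of $K(n)_*(Spin/SU)\to K(n)_*Y$. By Step 1 it is reduced, so it is a filtered union of smooth Hopf algebras. Hopf algebras are faithfully flat over their Hopf subalgebras. So the $E^2$-term
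\[
\Tor^{K(n)_*(Spin/SU)}\bigl(K(n)_*Y,K(n)_*\bigr)\Longrightarrow K(n)_*Y'
\]
is the tensor product of its zero line with $\Tor^H(K(n)_*,K(n)_*)$, which is an exterior algebra on $\Tor_1$. The spectral sequence is multiplicative, so it collapses. By (III) the abutment is even, so $\Tor_1=0$. Thus all higher Tor groups vanish. The same holds rationally, where $Spin/SU$ injects.

Now let $N=E_0Y\otimes^{\mathbb L}_{E_0(Spin/SU)}E_0$. This is a connective complex, and we have shown that its derived fibre at each prime of $E_0$ is discrete. We claim that $H_i(N\otimes^{\mathbb L}E_0/\fp)=0$ for all primes $\fp$ and all $i>0$. Otherwise take $\fp$ maximal among the exceptions. Every element outside $\fp$ then acts injectively on these groups, so they embed in the homology of the fibre at $\fp$, which is zero. Hence $N$ is a flat module. The bar spectral sequence for $E_*Y'$ is thus concentrated on its zero line, and the lemma follows.
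\end{proof}

The map $\cM(\ell)\to\cM_{FG}$ is faithfully flat onto the open substack of height at most $2$. By Lemma \ref{lem:bspin} and the Thom isomorphism, the following holds over this open substack:
\begin{equation}\label{eq:closed}
\text{$MU_*R$ is even and flat, and $\cX\to\cX_U$ is a closed immersion.}
\end{equation}

The elements of $\cS$ map to units in $\pi_*T$, since they are units modulo nilpotents. From now on we replace $R$ by $\cS^{-1}R$, and $\cX$ by the corresponding localization. Then $\gamma$ is an affine morphism $\cX\to\cM_{ell}$, and $\cX(\ell)=\gamma^{-1}\cM(\ell)$ is an affine scheme.

\begin{proposition}\label{prop:B}
There is a faithful $GL_2(\ZZ/\ell)$-Galois extension $R\to B$ with the following properties.
\begin{enumerate}
\item We have $\Spec B_0=\cX(\ell)$, and $B':=B\otimes_RT$ is $\TMF(\ell)$. For every even $R$-algebra $E$, the ring $B\otimes_RE$ is finite \'etale over $E$.
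\item The map $B_0\to B'_0$ is onto. Its kernel $I$ is the image of $\delta:B_0\tilde W\to B_0$.
\item After localization at a point of height at most $2$, the ring $B$ is even and Landweber exact.
\end{enumerate}
\end{proposition}

\begin{proof}
The torsor $\cX(\ell)\to\cX$ gives a compatible system of finite \'etale extensions of the cosimplicial $E_\infty$ ring $R\otimes MUP^{\otimes\bullet+1}$. By (II), this system descends to a faithful Galois extension $B$. Since $\cX(\ell)$ is affine, the descent spectral sequence of $B\otimes Y$ is concentrated on its zero line for every spectrum $Y$. This gives (1), and shows that the image of $\delta$ is $I_\delta$. Claim (3) follows from \eqref{eq:closed}.

The map $i$ is a section of $\gamma$, so $B_0\to B_0'$ is onto. Proposition \ref{prop:residue} gives $I_\delta\subset I$. By the same proposition, the tautological point of $\cX$ over $B_0/I_\delta$ and its image under $i\gamma$ become isomorphic in $\cX_U$, by an isomorphism which is the identity on the cubic curve. In particular both have height at most $2$. By \eqref{eq:closed} they are isomorphic in $\cX(\ell)$. Hence $I\subset I_\delta$.
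\end{proof}

Every elliptic curve has the automorphism $-1$, and we shall take its fixed points first. At $p=2$ this requires some Real homotopy theory; compare \cite{HK,HM}. All group actions are Borel actions.

Let $E$ be an even, Landweber exact $E_\infty$ ring of height at most $2$, with a $C_2$-action which is $(-1)^k$ on $\pi_{2k}$. For $p=2$, its $RO(C_2)$-graded homotopy fixed point spectral sequence begins with
\[
E_{2*}[\mathsf u^{\pm1},\mathsf a]/(2\mathsf a).
\]
Here $E_{2k}$ is placed in degree $k\rho$, and $\mathsf u$ has degree $4-2\rho$. The class $\mathsf a$ has degree $1-\rho$ and filtration $1$. We call $E$ \emph{regular} if $E_{2*}$ consists of permanent cycles, $d_3\mathsf u=v_1\mathsf a^3$ and $d_7\mathsf u^2=v_2\mathsf a^7$. For odd $p$, every such $E$ is called regular.

\begin{lemma}\label{lem:real}
\begin{enumerate}
\item If $E$ is regular, then $\pi^{C_2}_{k\rho}E=E_{2k}$ and $\pi^{C_2}_{k\rho-1}E=0$. Each $\pi_nE^{hC_2}$ is finitely generated over $E_0$. A flat equivariant map of regular rings induces a flat map of homotopy fixed points.
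\item Suppose that $E$ is Real oriented, and that $E_{2*}$ is ind-\'etale over a ring whose image consists of permanent cycles. Then $E$ is regular.
\item Regularity descends along faithfully flat equivariant maps.
\end{enumerate}
\end{lemma}

\begin{proof}
For odd $p$ there is no higher cohomology and the claims are clear. Let $p=2$.

For (1), recall that $2,v_1$ is a regular sequence and that $(2,v_1,v_2)$ is the unit ideal. So the eighth page vanishes in filtrations $\geq7$, and every page commutes with flat base change. In degree $k\rho$, the classes of positive filtration below $7$ are multiples of $\mathsf a^4\mathsf u^{-1}$. In degree $k\rho-1$, the classes of filtration below $7$ are multiples of $\mathsf a^3\mathsf u^{-1}$. On both, $d_3$ is injective.

For (2), the first differential which is non-zero on $E_{2*}$ would be a derivation over the given ring, and so it vanishes. The differentials on $\mathsf u$ and $\mathsf u^2$ come from the Real orientation \cite{HK}.

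For (3), each page for the source injects into the same page for the target, by induction and faithful flatness. So the source has the same differentials.
\end{proof}

By (IV) and Lemma \ref{lem:real}(2), the ring $\TMF(\ell)$ is regular for the action of $-1$. Finally, let $p=2$ or $3$. Away from $j=0$, the group $GL_2(\ZZ/\ell)/\pm1$ acts freely on $\cM(\ell)\otimes\FF_p$. So for every subgroup $\Gamma$ of this group there are a function $\beta$ on $\cM(\ell)$ and an integer $m\geq1$ with
\begin{equation}\label{eq:beta}
\sum_{g\in\Gamma}g\beta\equiv j^m\pmod p .
\end{equation}

\section{The topological index of a determinantal cycle}\label{sec:vanish}

\begin{theorem}\label{thm:vanish}
For every finite spectrum $F$ with a map to $W$, the composite $F\to W\xrightarrow{\delta}R\to T$ is null. Consequently, every determinantal cycle has topological index zero.
\end{theorem}

\begin{proof}
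The second claim follows from the first and \eqref{eq:rel}, because the orientation is an $E_\infty$ map and $D_k$ of a null map is null. By Proposition \ref{prop:residue}, the class of $\delta$ vanishes in $E^0\tilde W$ when $E$ is $\TMF(\ell)$ or a completion of it. We must descend this statement.

\step{1}{Odd primes.}

Localized at an odd prime $p$, the spectrum $W$ is a retract of $\tilde W$. By \eqref{eq:W}, the function spectrum $\mathrm{Map}(\tilde W,T)$ is a module over $T\otimes MSU$, which is complex orientable. The base change of this ring to $\TMF(\ell)$ is therefore faithfully flat. So $T^0\tilde W$ injects into $\TMF(\ell)^0\tilde W$, and $\delta$ vanishes. In particular, the class $\delta|_F\in T^0(F)$ is killed by a power of $2$. We now localize at $2$.

\step{2}{The supersingular point.}

Let $E=L_{K(2)}\TMF(3)$, which is regular, and let $\fm$ be its maximal ideal. By the transfer, $(L_{K(2)}T)^0W$ injects into
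\[
(E^{hQ_8})^0W=\pi_0N^{h(Q_8\times C_2)},\qquad N=\mathrm{Map}(\tilde W,E).
\]
Let $C\subset Q_8\times C_2$ be generated by the product of $-1$ and conjugation. The quotient by $C$ is $Q_8$.

The homology of $\tilde W$ and of $MSU$ is free, and is generated by the images of Thom spectra over products of copies of $\CP^\infty$. These Thom spectra have cells $S^{k\rho}$. By Lemma \ref{lem:real}(1), both $E\otimes\tilde W$ and $E\otimes MSU$ are $C$-equivariantly sums of spectra $\Sigma^{k\rho}E$. Hence $\pi_0N^{hC}=\pi_0N$, and $\pi_*N^{hC}$ is a $Q_8$-equivariant module over $E_0MSU$.

We claim that $Q_8$ acts freely on $\Spec(E_0MSU/\fm)$. A geometric point is a $\Theta^2$-structure on a formal group of height $2$ \cite{AHS}. Over an algebraically closed field, this formal group has no non-trivial characters and no non-trivial commutative extensions by $\widehat{\mathbb G}_m$. So the structure is the second difference of a unique normalized coordinate $z$. If $-1$ fixed it, we would have $[-1]^*z=z$, which is false. Since $-1$ is the only involution in $Q_8$, the claim follows.

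So some element of $E_0MSU$ has trace congruent to $1$ modulo $\fm$. This trace acts invertibly on the $\fm$-complete module $N$, and hence on $N^{hC}$. It also annihilates $H^s(Q_8,\pi_*N^{hC})$ for $s>0$. Therefore these groups vanish, and $(E^{hQ_8})^0W$ injects into $\pi_0N=E^0\tilde W$. Thus $\delta$ vanishes $K(2)$-locally.

Since $T^0(F)$ is finitely generated, $\delta|_F$ is killed by an element $f\in T_0$ outside the supersingular maximal ideal.

\step{3}{The ordinary points.}

Let $B'=\TMF(3)$ and $\bB'=B'^{h\{\pm1\}}$. The ring $B'\otimes B'$ is regular for the diagonal action of $-1$. Indeed, its homotopy is generated by the two factors and by the coefficients comparing two Real orientations. By Lemma \ref{lem:real}(1), its fixed point ring is faithfully flat over each copy of $\bB'$. So, with $O=\pi_0(B'\otimes B')[j^{-1}]$, the two base changes of $\bB'^0(F)$ to $O$ agree.

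Isomorphisms between formal groups of height one are pro-\'etale. Hence $O/2$ is flat over $B'_0/2\otimes_{\FF_2}B'_0/2$. Also $f$ is not a zero divisor in $B'_0/2$. Therefore $f$, acting through the first factor, is injective on the $2$-power torsion of any module induced through the second factor. It follows that the image of $\delta|_F$ in $\bB'^0(F)$ is killed by a power of $j$.

Take $\beta$ as in \eqref{eq:beta} for the whole group, and put $b=\Tr(\beta)\in T_0$. By Lemma \ref{lem:galois}(1), a power of $b$ kills $\delta|_F$. The elements $2$, $b$ and $f$ generate the unit ideal, so $\delta|_F=0$.
\end{proof}

We may now define the assembly map by $\mu(M/P)=\ind(M)\,\ind(P)^{-1}$.

\section{Geometric elliptic homology = topological elliptic homology}\label{sec:main}

By \eqref{eq:twist} and \eqref{eq:rel}, the Main Theorem is the case $Q=Q_\alpha$ of the following result. Recall that $\cS$ has been inverted in $R$.

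\begin{theorem}\label{thm:main}
Let $Q$ be an $A$-module, and put $M=Q\otimes_AR$. The sequence
\[
\bigoplus_{k\ge1}\pi_*(M\otimes D_kW)\longrightarrow\pi_*M\longrightarrow\pi_*(M\otimes_RT)\longrightarrow0
\]
is exact.
\end{theorem}

\begin{proof}
The sequence is a complex by Theorem \ref{thm:vanish}. It commutes with filtered colimits, so we may assume that $Q$ is compact.

\step{1}{Localization.}

It suffices to prove exactness after localizing at a prime number $p$, and then after strict henselization at a prime $\fp$ of $R_0$. By Lemma \ref{lem:galois}(2), the primes of $B_0$ over $\fp$ form one finite orbit.

Suppose that none of them contains $I$. Then some $v\in I$ lies in none of them, and its norm is a unit at $\fp$. By Proposition \ref{prop:B}(2) and Lemma \ref{lem:galois}(3), this norm comes from some $R_0(D_kW)$. So, at $\fp$, the first map is onto and $T$ vanishes.

Otherwise $\fp$ lies under a geometric point of $\cM(\ell)$, with elliptic curve $\cE$. We replace $R$ by its strict henselization, and $T$ by the corresponding base change. Then $B$ becomes a product of strictly henselian local rings, and we replace it by the factor containing our point. It is now a Galois extension of $R$ with group $G=\Aut(\cE)$. By Proposition \ref{prop:B}, it is even and Landweber exact of height at most $2$.

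The ring $B'=B\otimes_RT$ has $B'_0=B_0/I$. This is a strict henselization of $\cM(\ell)$, so it is Noetherian. Put
\[
\Gamma=G/\pm1,\qquad C=B\otimes_AB',
\]
and let $\bB,\bB',\bC$ be the homotopy fixed points of $-1$, acting diagonally on $C$. Write $\fm=(p,v_1)$.

\step{2}{The ring $\bC$ is faithfully flat over $\bB$. The rings $\bC$ and $\bC\otimes_RT$ are flat over $\bB'$, acting through the second factor.}

By \eqref{eq:shear} and Proposition \ref{prop:B}(1), the ring $C$ is ind-\'etale over $B'[BSpin]$. By Lemma \ref{lem:bspin}, it is even and flat over $B'$. So $p,v_1$ is a regular sequence on both $B_0$ and $C_0$. By the usual flatness criterion for a non-zero-divisor, applied twice, we can check flatness of $C_0$ over $B_0$ on three strata. On each stratum we compare $C$ with $B\otimes B'$, which is flat over $B$, by means of the bar construction.
\begin{itemize}
\item Rationally, $A$ is an exterior algebra on a class of degree $3$. So $C$ is polynomial over $B\otimes B'$ on a class of degree $4$.
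\item Modulo $p$ and with $v_1$ inverted, $B\otimes B'\to C$ is an equivalence by (III).
\item Modulo $\fm$, the ring $\pi_0(B\otimes A)$ is ind-\'etale over $B_0$ by (III). So the bar spectral sequence collapses, and $C_0/\fm$ is ind-\'etale over $\pi_0(B\otimes B')/\fm$. The ring $B'_0/\fm$ is zero or algebraic over $\FF_p$, and isomorphisms between formal groups of height $2$ are pro-\'etale. Hence
\begin{equation}\label{eq:etale}
C_0/\fm\text{ is ind-\'etale over }B_0/\fm .
\end{equation}
\end{itemize}
Thus $C$ is flat over $B$. It is faithfully flat, since the multiplication $C\to B'$ lifts the closed point. By base change, $C\otimes_RT=B'\otimes_AB'$ is flat over the first factor. By symmetry it is flat over the second.

Next, $-1$ acts by $(-1)^k$ on $\pi_{2k}$ of all these rings. They are torsion free, so we may check this rationally. The rational homotopy of $R$ lies in degrees divisible by $4$. So $-1\in\mathbb G_m$ is an automorphism of every point of $\cX\otimes\mathbb Q$, and $\gamma$ sends it to the inversion of the curve. This proves the claim for $B$. It follows for $C$, which is rationally generated by $B$, $B'$ and $R\otimes_AT$.

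For $p=2$, the ring $C$ is Real oriented through $B'$. By Lemma \ref{lem:bspin}, the module $B'_*BSpin$ is spanned by classes coming from Real $SU$-bundles over products of copies of $\CP^\infty$. These classes are permanent cycles, since the bundles are equivariantly spin. By Lemma \ref{lem:real}(2), the ring $C$ and its quotient $C\otimes_RT$ are regular. By Lemma \ref{lem:real}(3), so is $B$. Step 2 now follows from Lemma \ref{lem:real}(1).

\step{3}{Exactness on the cover $\bB$.}

We have $\pi_0\bB=B_0$. The ideal $I$ is the image under $\delta$ of the homology of Thom spectra over maximal tori. These have cells $S^{k\rho}$. By Lemma \ref{lem:real}(1), every $v\in I$ therefore lies in the image of $\pi_0(\bB\otimes W)$. Define
\[
Y=\bigoplus_{H\subset\Gamma,\ v\in I}\bB^{hH}\longrightarrow R,\qquad y\longmapsto\Tr_H^\Gamma\bigl(N^H(v)y\bigr).
\]
By Lemma \ref{lem:galois}(3), this map factors through $\bigoplus_kR\otimes D_kW$. Each summand factors through $R\otimes D_kF$ for a finite $F$. So by Theorem \ref{thm:vanish}, the map lifts to the fibre $J$ of $R\to T$. Let $K$ be the fibre of $Y\to J$. It suffices to prove that the two boundary maps
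\begin{equation}\label{eq:bdry}
\pi_*(M\otimes_RT)\to\pi_{*-1}(M\otimes_RJ),\qquad\pi_*(M\otimes_RJ)\to\pi_{*-1}(M\otimes_RK)
\end{equation}
are zero.

The map $\bC\to\bC\otimes_RT$ is a map of flat $\bB'$-modules. On $\pi_0$ it is onto, with kernel $IC_0$. So $J\otimes_R\bC$ is flat over $\bB'$. The module $Y\otimes_R\bC$ is free over $\bC$, and the summands with $H=1$ map onto $IC_0$. So $K\otimes_R\bC$ is also flat over $\bB'$.

The two $A$-algebra structures on $\bC$ agree. Hence, for $N=K,Y,J,R,T$,
\begin{equation}\label{eq:flat}
\pi_*(M\otimes_RN\otimes_R\bC)=\pi_*(Q\otimes_A\bB')\otimes_{B'_0}\pi_0(N\otimes_R\bC).
\end{equation}
So the maps \eqref{eq:bdry} vanish after base change to $\bC$. By faithful flatness, they vanish after base change to $\bB$.

If $|\Gamma|$ is a unit, then so is $\Tr(1)$, and Lemma \ref{lem:galois}(1) finishes the proof. We may therefore assume that $p=2$ or $3$, and that $\cE$ is the supersingular curve over $k=\overline\FF_p$. Then $\fm$ generates the maximal ideal of $B'_0$.

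Take $\beta$ as in \eqref{eq:beta}, and put $b=\Tr(\gamma^*\beta)\in R_0$. By Proposition \ref{prop:gamma}, the ideals $(p,b)$ and $\fm$ of $B_0$ have the same radical. Since $\Tr(1)-|\Gamma|$ is nilpotent, a power of $p$ also lies in the transfer ideal.

\step{4}{The maps \eqref{eq:bdry} vanish if $Q$ is replaced by $Q\otimes F$, where $F$ is a finite spectrum of type at least $2$.}

We make this replacement throughout the step.

(i) \emph{Comparison with $B'[BSpin]$.} The ring $C$ is a $G\times G$-Galois extension of $R\otimes_AT$. Let $R^h$ be the strict henselization of $R\otimes_AT$ at the point given by multiplication to $T$. By \eqref{eq:shear}, it is also a strict henselization of $T[BSpin]$. Let $C^h$ be the local factor of $C\otimes_{R\otimes_AT}R^h$ which maps to $B'$.

The closed point of $C^h$ records an isomorphism between the two formal groups, and $G$ acts faithfully on $\widehat\cE$. So the stabilizer of $C^h$ is the diagonal $G$, and $C^h$ is $G$-Galois over $R^h$. We obtain equivariant maps
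\[
B\longrightarrow C^h\simeq B'[BSpin]\otimes_{T[BSpin]}R^h\longrightarrow B'.
\]
By \eqref{eq:etale}, the map $B_0/\fm\to C^h_0/\fm$ is an ind-\'etale local map out of a strictly henselian ring. So it is an isomorphism. By flatness,
\begin{equation}\label{eq:modm}
B_0/\fm^n\cong C_0^h/\fm^n\quad\text{for all }n,\qquad Q\otimes_AB\simeq Q\otimes_AC^h .
\end{equation}

(ii) \emph{The group action.} Let $x$ be the Weierstrass coordinate of $\cE$. The function $u=z\bar z$ is a parameter at infinity on the $x$-line $\cE/\pm1$. By (III), the Hopf algebra $\pi_0B'[BSpin]/\fm$ is the continuous dual of the ring of symmetric functions in $u$. So it is the symmetric algebra on the continuous dual $\Omega$ of $uk[[u]]$, equivariantly for $G$. The residue pairing gives
\[
uk[[u]]\cong k((x^{-1}))/k[x],\qquad\Omega\cong k[x]\,dx .
\]

Let $P$ be the Sylow $p$-subgroup of $\Gamma$. For $p=2$, the curve is $y^2+y=x^3$, and $P$ acts by $x\mapsto x+r$ with $r\in\FF_4$. For $p=3$, the curve is $y^2=x^3-x$, and $P$ acts by $x\mapsto x+r$ with $r\in\FF_3$. In both cases $P$ acts freely on the affine line. So $\Omega$ is projective, and hence free, over $k[P]$.

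Choose a basis of $\Omega$ which $P$ permutes freely. Lift it equivariantly to elements $t$ of the augmentation ideal of $\pi_0\bB'[BSpin]=\pi_0B'[BSpin]$. A monomial in the $t$ with stabilizer $H$ has the form $\prod_{h\in H}h\nu$ for a monomial $\nu$. The norm $N^H(\nu)$ defines an equivariant map $\mathrm{Ind}_H^P\bB'\to\bB'[BSpin]$. After base change to $B'$, the sum of these maps over the orbits of monomials is a map of flat modules which is an isomorphism modulo $\fm$. So the sum becomes an equivalence after tensoring with $Q$.

It follows that the augmentation
\[
\pi_*\bigl(Q\otimes_A\bB'[BSpin]^{hP}\bigr)\longrightarrow\pi_*\bigl(Q\otimes_A\bB'^{hP}\bigr)
\]
is onto, and that its kernel is spanned by classes $\Tr_H^P(N^H(t)y)$. By flat base change to $R^h$, the same is true with $(C^h)^{h\{\pm1\}}$ in place of $\bB'[BSpin]$.

(iii) \emph{Passage to the relations.} By \eqref{eq:modm} and the surjectivity of $B_0\to B_0'$, for any $n$ we can write
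\[
t=v+p^nd_1+b^nd_2,\qquad v\in I,\quad d_1,d_2\in C^h_0 .
\]
By \eqref{eq:norm}, the class $N^H(t)$ is then a sum of transfers from subgroups $L\subset H$. Each term is a multiple of $N^L(hv)$ for some $h$, or of $N^L(p)^n$, or of $N^L(b)^n$. By Lemma \ref{lem:galois}(1), the last two act as zero on $F\otimes\bB^{hL}$ when $n$ is large.

Using \eqref{eq:modm} again, we conclude that
\[
\pi_*(M\otimes_R\bB^{hP})\longrightarrow\pi_*(M\otimes_R\bB'^{hP})
\]
is onto, and that its kernel is spanned by classes $\Tr_L^P(N^L(v)y)$ with $v\in I$. The element $\Tr_P^\Gamma(1)$ is a unit. Applying $\Tr_P^\Gamma$, we see that $\pi_*M\to\pi_*(M\otimes_RT)$ is onto, and that its kernel is the image of $\pi_*(M\otimes_RY)$. This proves Step 4.

\step{5}{Removing the coefficients.}

Return to an arbitrary compact $Q$. Let $L$ be $M\otimes_RJ$ or $M\otimes_RK$, and let $r\in\pi_dL$ lie in the image of the corresponding map \eqref{eq:bdry}. By Step 3 and Lemma \ref{lem:galois}(1), the class $r$ is killed by $b$ and by a power of $p$.

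The spectrum $R/(p^n,b^m)$ is $K(0)$- and $K(1)$-acyclic, since this is true after base change to $B$. By the telescope theorem at height one, it is a filtered colimit of finite spectra of type at least $2$ \cite{Mi}. So its unit factors through a map $\Sph\to F$ with $F$ as in Step 4. By Step 4 and naturality, $r$ maps to zero in $L\otimes F$. Hence
\begin{equation}\label{eq:dies}
r\text{ maps to zero in }\pi_d\bigl(L/(p^n,b^m)\bigr)\text{ for all }n,m .
\end{equation}

Each group $\pi_d(Q\otimes_A\bB')$ is finitely generated over the Noetherian ring $B_0'$, and the same holds for $Q/p^n$. By \eqref{eq:flat}, the $p$-power torsion of $\pi_d(L\otimes_R\bC)$ has bounded exponent. So does the $b$-power torsion of $\pi_d(L/p^n\otimes_R\bC)$, because $(p,b)$ and $\fm$ have the same radical in $C_0$. By faithful flatness, the same is true over $\bB$. The kernel of restriction to $\bB$ is killed by $b$ and by a fixed power of $p$. Therefore $\pi_dL$ has bounded $p$-power torsion, and $\pi_d(L/p^n)$ has bounded $b$-power torsion.

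By \eqref{eq:dies}, the image of $r$ in $\pi_d(L/p^n)$ has the form $b^my$ for every $m$. Here $y$ is $b$-power torsion, since $r$ is. Taking $m$ large shows that this image is zero. So $r=p^ny'$ for every $n$, and $y'$ is $p$-power torsion. Taking $n$ large gives $r=0$.
\end{proof}

\section{Final remarks}\label{sec:final}

The description of the supersingular points also shows that string bordism does not determine $\TMF$ by a change of coefficients.

\begin{theorem}\label{thm:CF}
Let $p=2$ or $3$. There is a finite complex $X$ such that the map
\[
\Omega_*^{String}(X)\otimes_{\Omega_*^{String}}\pi_*\TMF\longrightarrow\TMF_*(X)
\]
is not injective after localization at $p$.
\end{theorem}

\begin{proof}
The map is onto by Theorem \ref{thm:main}. If it were always injective, it would be an isomorphism for all spectra, and in particular for $MU$. Since $\pi_*R\to\pi_*T$ is onto, the ideal of $\cM_{ell}$ in $\cX$ would then be generated by the kernel $\mathfrak k$ of this map.

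In the local ring at the supersingular point, we would have $I=\sum_n\mathfrak k_{2n}\cdot\pi_{-2n}B$. The Sylow $p$-subgroup of $G$ fixes the image of $\mathfrak k$, and acts trivially on the line $\pi_{-2n}B\otimes k$. So it would act trivially on $I\otimes_{B_0}k$. But this vector space maps onto the cotangent space of $B_0/\fm$. By Step 4 above, that cotangent space is $k[x]\,dx$, on which the Sylow subgroup acts by non-trivial translations.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} applies to every $A$-module. It therefore also describes the relative groups $\TMF_*(X,Y;\alpha)$, by twisted string manifolds whose boundary maps to $Y$. In particular, $\Ell_*$ is a twisted homology theory.
\end{remark}

\begin{remark}
The inversion of $\cS$ is essential to our argument, since level structures exist only on smooth curves. We make no claim about connective $\mathrm{tmf}$, or about the conjectured $2$-local splitting of $MString\to\mathrm{tmf}$.

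We also do not construct an analytical index. However, the Main Theorem says exactly what one would have to satisfy. A homomorphism of $\Omega_*^{String}$-modules out of $\Omega_*^{String}(X,\alpha)$, into a module on which $\cS$ acts invertibly, factors through $\TMF_*(X,\alpha)$ if and only if it vanishes on determinantal cycles.
\end{remark}

\end{document}
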